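\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{PropositionA}{Proposition}
\renewcommand{\thePropositionA}{\Alph{PropositionA}}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Du}{\mathsf{D}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Diff}{Diff}

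\begin{document}
\title{Exotic real Lagrangians in complex projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that real Lagrangians in $\C P^n$ are not unique in general. For every prime $p\geqslant 7$ and $n=4p^2-7$ we construct $(p+1)/2$ antisymplectic involutions of $(\C P^n,\FS)$, all smoothly isotopic to complex conjugation, whose fixed point sets are pairwise inequivalent under symplectomorphisms. In particular, $\C P^n$ carries real symplectic structures that cannot be deformed to a K\"ahler one. The geometric input holds in every dimension: the connected sum of a local Lagrangian knot with its complex conjugate is real.
\end{abstract}

\section{Introduction}

An \emph{antisymplectic involution} of a symplectic manifold $(M,\omega)$ is a diffeomorphism $R$ with $R^2=\mathrm{id}$ and $R^*\omega=-\omega$. A nonempty set of the form $\Fix(R)$ is a \emph{real Lagrangian}. The basic example is $\R P^n\subset(\C P^n,\FS)$, which is fixed by complex conjugation. We write $R_0$ for complex conjugation, both on $\C P^n$ and on $\C^n$.

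Kim \cite{Kim1} raised the problem of the uniqueness and classification of real Lagrangians. He showed that a closed symplectic manifold determines their cobordism class and, using \cite{LW}, that $\R P^2$ is the only real Lagrangian in $\C P^2$ up to Hamiltonian isotopy. Later results confirmed that being real is a strong condition. The monotone $S^2\times S^2$ contains infinitely many monotone tori, but only the Clifford torus is real \cite{Kim2}; for obstructions in higher dimensions see \cite{Bre}. Kharlamov and Shevchishin \cite{KhS} announced that every real rational symplectic $4$-manifold can be deformed equivariantly to a K\"ahler one. In every dimension, a real Lagrangian in $\C P^n$ is monotone with minimal Maslov number $n+1$, and is therefore homotopy equivalent to $\R P^n$ by Konstantinov--Smith \cite{KoS}.

This leaves the question whether Kim's theorem on $\C P^2$ holds for all $\C P^n$. Our main result answers it in the negative.

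\begin{maintheorem}
Let $p\geqslant 7$ be a prime and let $n=4p^2-7$. There are antisymplectic involutions $R_0,R_1,\dots,R_{(p-1)/2}$ of $(\C P^n,\FS)$ with the following properties.
\begin{enumerate}
\item[(1)] For $i\ne j$, no symplectomorphism of $\C P^n$ maps $\Fix(R_i)$ to $\Fix(R_j)$. In particular, $\Fix(R_j)$ is not Hamiltonian isotopic to $\R P^n$ for $j\neq0$.
\item[(2)] $R_j=f_jR_0f_j^{-1}$ for a diffeomorphism $f_j$ that is smoothly isotopic to the identity, by an isotopy supported in an arbitrarily small ball.
\end{enumerate}
\end{maintheorem}

The first example lies in $\C P^{189}$, and the number of classes of real Lagrangians in $\C P^n$ is unbounded as $n$ varies. By (2), no invariant of smooth involutions distinguishes the $R_j$. They also show that the Kharlamov--Shevchishin statement fails in high dimensions, already for projective space (Corollary~\ref{cor:kahler}).

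The proof has two parts. A \emph{Lagrangian knot} is the image $K\subset\C^n$ of a Lagrangian embedding of $\R^n$ that is the standard inclusion outside a compact set. We write $\overline K=R_0(K)$, and $K\#K'$ for the knot obtained by placing $K$ and $K'$ side by side.

\begin{PropositionA}\label{prop:A}
For every Lagrangian knot $K\subset\C^n$, the knot $K\#\overline K$ is the fixed point set of an antisymplectic involution of the standard $\C^n$ that agrees with $R_0$ outside a compact set.
\end{PropositionA}

Lagrangian knots in $\C^2$ are trivial \cite{EP}. In high dimensions we need more than a nontrivial knot: we need one that is not cancelled by its conjugate, and that remains visible in $\C P^n$. We detect this by a class $\tau(K)\in\pi_n\T$, where $\T$ is Waldhausen's space of tubes. It is defined in Section~\ref{sec:gf} and is additive under $\#$.

\begin{PropositionA}\label{prop:B}
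For $p$ and $n$ as in the main theorem, there is a Lagrangian knot $K\subset\C^n$ such that $\tau(K)$ is defined, is nonzero of $p$-power order, and satisfies $\tau(\overline K)=\tau(K)$.
\end{PropositionA}

Tubes entered Lagrangian topology through the work of Kragh \cite{Kra} and were developed in \cite{ACGK,AACK,AIS}. The work closest to Proposition~\ref{prop:B} is OpenAI's counterexample \cite{OAI} to the nearby Lagrangian conjecture in $T^*(S^9\times S^{N-1})$. Three ideas used in Section~\ref{sec:gf} are due to that paper: coupling a family of tubes linearly to a sphere, separating double points by a rescaling, and using the tube class as the obstruction. Its example rests on a $2$-primary computation, is not local, and does not concern involutions. What we add is Proposition~\ref{prop:A}, a conjugation-invariant tube class of odd order, its localization in a ball by means of an exotic sphere, and the passage to $\C P^n$.

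\subsubsection*{Organization of the paper}
Section~\ref{sec:top} contains the input from homotopy theory and differential topology. In Section~\ref{sec:gf} we define $\tau$ and prove Proposition~\ref{prop:B}. Proposition~\ref{prop:A} and the main theorem are proved in Section~\ref{sec:main}. Section~\ref{sec:kahler} draws the consequences for real symplectic structures.

\section{Topology of tubes}\label{sec:top}

Throughout, $p\geqslant7$ is a prime and
$$
q=2p-2,\quad d=2q+1,\quad b=pq-2,\quad N=b+2,\quad n=d+2b=4p^2-7.
$$
The only exception is the proof of Proposition~\ref{prop:A}, where $n$ is arbitrary. Note that $N$ is even, that $n\equiv5 \bmod 8$, and that $b\geqslant 3d+4$.

\subsection{The tube space}
A $C^1$ function $h\colon\R^m\to\R$ is \emph{regular homogeneous} if $h(sw)=s^2h(w)$ for $s\geqslant0$ and $\nabla h(w)\neq0$ for $w\ne0$. We give these functions the $C^1$ topology on the unit sphere. Compact families can be approximated by families that are smooth away from $w=0$, and the functions with a given \emph{negative domain} $\{h\leqslant0\}\cap S^{m-1}$ form a convex set. Hence families of regular homogeneous functions up to homotopy are the same as families of smooth domains in $S^{m-1}$ up to isotopy.

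Let $\T_{k,l}$ be the path component of $Q_{k,l}(w^-,w^+)=-|w^-|^2+|w^+|^2$ on $\R^k\times\R^l$. The \emph{tube space} $\T$ is the homotopy colimit of the $\T_{k,l}$ under adding positive and negative squares of new variables. For the comparison with Waldhausen's model see \cite[\S3.6]{AIS} and \cite[\S2]{OAI}. Quadratic forms give a map $BO\to\T$. The maps
$$
\iota\colon\T_{k,l}\to\T_{l,k},\qquad (\iota h)(w^+,w^-)=-h(w^-,w^+),
$$
define a based involution $\iota$ of $\T$.

Let $H(D^m)$ be the space of partitions of $D^m\times[-1,1]$ into two $h$-cobordisms that are standard near the side boundary, and let $\Hs$ be its stabilization in $m$. Inserting a partition into a box across the hypersurface $\{Q_{k,l}=0\}\subset S^{k+l-1}$ gives a map $j\colon H(D^{k+l-2})\to\T_{k,l}$. Let $\Wh$ be the cofibre of the unit $\Sph\to\K(\Sph)$, where $\K(\Sph)$ is the algebraic $K$-theory of the sphere spectrum. We denote by $\Du$ the involution of $K$-theory, and of $\Wh$, given by dualizing modules. We use the following known results.

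\begin{theorem}\label{thm:wald}\
\begin{enumerate}
\item[(1)] {\rm(Waldhausen \cite{Wal}, B\"okstedt \cite{Bok})} The maps $j$ stabilize to a homotopy fibre sequence $\Hs\xrightarrow{j}\T\to BG$, where $BG$ classifies stable spherical fibrations. The map $BO\to\T$ is a rational equivalence.
\item[(2)] {\rm(Waldhausen--Jahren--Rognes \cite{WJR}, Igusa \cite{Igu})} We have $\Hs\simeq\Omega^{\infty+1}\Wh$. The map $\pi_iH(D^m)\to\pi_i\Hs$ is bijective if $m\geqslant\max(2i+7,3i+4)$.
\item[(3)] {\rm(Vogell \cite[\S2]{Vog}; see also \cite[\S3]{BFJ}, \cite[\S5]{ME})} After inverting $2$, the map $\pi_iH(D^m)\to\pi_{i+1}\Wh$ takes the involution that turns partitions upside down to $\varepsilon\Du$, where the sign $\varepsilon$ depends only on $m$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:sign}
On $\pi_i\Hs[\frac12]=\pi_{i+1}\Wh[\frac12]$ we have $\iota_*j_*=j_*\Du$.
\end{lemma}
\begin{proof}
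Work in $\T_{k,k}$ with $k$ large. The map $\iota$ exchanges the two sides of the hypersurface. So it turns an inserted partition upside down, up to moving the box and possibly reflecting $D^{2k-2}$. A reflection of the disc acts trivially in the stable range, because stable $h$-cobordism spaces form a homotopy functor. Thus $\iota_*j_*=\varepsilon j_*\Du$, with the same sign $\varepsilon$ in degrees $i$ and $4$.

On $BO$ the involution $\iota$ takes a subspace to its orthogonal complement. Hence it acts by $-1$ on $\pi_4\T\otimes\Q=\pi_4BO\otimes\Q=\Q$. The duality $\Du$ acts by $-1$ on $\pi_5\Wh\otimes\Q=K_5(\Z)\otimes\Q$ by \cite{FH}. Since $j$ is a rational equivalence, $\varepsilon=1$.
\end{proof}

\subsection{A self-dual torsion class}
By Toda's computations, see \cite[Chapter 4]{Rav}, the $p$-primary stable stems $\pi_i^s$ with $0<i\leqslant n=(2p+2)q-3$ consist of the image of $J$, in degrees $\equiv-1\bmod q$, and of groups of order $p$ with the following generators.
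$$
\begin{array}{c|c@{\qquad}c|c}
\text{generator}&\text{degree}&\text{generator}&\text{degree}\\ \hline
\beta_1&pq-2&\alpha_1\beta_1&(p+1)q-3\\
\beta_1^2&2pq-4&\alpha_1\beta_1^2&(2p+1)q-5\\
\beta_2&(2p+1)q-2&\alpha_1\beta_2&(2p+2)q-3
\end{array}
$$
The class in the next proposition comes from the $p$-torsion in $\pi_{4p-2}\Wh$ found by Rognes \cite{Rog}.

\begin{proposition}\label{prop:class}
There is a class $a\in\pi_d\T_{N/2,N/2}$ of $p$-power order such that
\begin{enumerate}
\item[(1)] $\iota_*a=a$ in $\pi_d\T$;
\item[(2)] if the stable class of $\vartheta\in\pi_n(S^d)$ has $p$-component $\pm\beta_1^2$, then $a\circ\vartheta\in\pi_n\T$ is nonzero and has $p$-power order.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a summand of $\C P^\infty$.} After $p$-completion, $\Sigma^\infty\C P^\infty$ and the stunted projective spectrum $\C P^\infty_{-1}$ split according to the dimensions of cells modulo $q$, see \cite{Rog}. They have a common summand $\X$ with one cell $e_i$ in each dimension $2+iq$, $i\geqslant0$. If $\zeta$ generates $H^2(\C P^\infty;\mathbb F_p)$, then $\mathcal P^1\zeta=\zeta^p$ and $\mathcal P^1\zeta^p=0$. In the Atiyah--Hirzebruch spectral sequence for $\pi_*\X$, the first possible differential therefore satisfies, up to a unit,
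\begin{equation}\label{eq:diff}
d^q(\gamma e_1)=\alpha_1\gamma e_0,\qquad d^q(\gamma e_2)=0\qquad(\gamma\in\pi_*^s).
\end{equation}
We draw three conclusions.
\begin{enumerate}
\item[(i)] Since $\alpha_1^2=0$, the class $\alpha_1e_1$ survives. Its coefficient defines a surjection $c\colon\pi_d\X\to\Z/p$. A self-map of $\X$ that is the identity on $\pi_2$ preserves $c$, because it commutes with $\mathcal P^1$.
\item[(ii)] If $c(\xi)\ne0$, then $\xi\beta_1^2\neq0$. Indeed, this product is represented by a unit multiple of $\alpha_1\beta_1^2e_1$. A differential hitting it would start from some $\gamma e_i$ with $i\geqslant2$ and $|\gamma|=(2p+2-i)q-4$. By the table the only candidate is $\beta_1^2e_2$, which \eqref{eq:diff} excludes.
\item[(iii)] $\pi_{(2p+1)q-2}\X=0$. The only generator in this degree is $\beta_1^2e_1$, and it supports a nonzero differential.
\end{enumerate}

\emph{Step 2: algebraic $K$-theory.} In this step all spectra are $p$-completed. We have $\TC(\Sph)\simeq\Sph\vee\Sigma\C P^\infty_{-1}$ by \cite{BHM}, and $\K(\Sph)$ is the homotopy pullback of $\K(\Z)\to\TC(\Z)\leftarrow\TC(\Sph)$ by \cite{Dun}. The trace map $\K(\Sph)\to\TC(\Sph)$ factors through $\K(\Sph_p)$, which is the connective cover of $\TC(\Sph)$ by \cite{Dun,HM}. Thus there are maps
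$$
\Sigma\X\xrightarrow{\ s\ }\K(\Sph_p)\xrightarrow{\ t\ }\Sigma\X,\qquad ts\simeq\mathrm{id}.
$$
The duality $\Du$ acts compatibly on $\K(\Sph)\to\K(\Sph_p)\to\K(\Z_p)$. Since $\Sph_p\to H\Z_p$ is $(2p-3)$-connected,
$$
\pi_3\K(\Sph_p)\cong K_3(\Z_p;\Z_p)\cong H^1(\Q_p;\Z_p(2)).
$$
The last isomorphism is given by the second \'etale Chern class, see \cite[Chapter VI]{Wei}, and $c_2$ is invariant under dualization. Hence $t\Du s$ is the identity on $\pi_3$, and by (i) it preserves $c$.

Choose $\xi\in\pi_d\X$ with $c(\xi)=1$. In positive even degrees, $\pi_*\TC(\Z)$ vanishes unless the degree is divisible by $q$ \cite{BM}. So $\pi_{d+1}\TC(\Z)=0$, and $s\xi$ lifts to a class $a'\in\pi_{d+1}\K(\Sph)$. Then $a'+\Du a'$ is fixed by $\Du$, and $c\,t(a'+\Du a')=2\ne0$.

Before completion, $\K(\Sph)$ has finite type and $\pi_{d+1}\K(\Sph)$ is finite, see \cite{Rog}. Moreover $t$ induces a map $\Wh\to\Sigma\X$, since $\Sigma\X$ is $2$-connected. We have thus found a class $a_0\in\pi_d\Hs$ of $p$-power order with $\Du a_0=a_0$ and $c\,t(a_0)\neq0$.

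\emph{Step 3: tubes.} Since $b\geqslant3d+4$, we may regard $a_0$ as an element of $\pi_dH(D^b)$. Put $a=j_*a_0\in\pi_d\T_{N/2,N/2}$. Lemma~\ref{lem:sign} gives (1).

As $\Hs$ is an infinite loop space, $a_0\circ\vartheta=\pm a_0\beta_1^2$. This class has $p$-power order, and its image under $t$ is nonzero by (ii). The kernel of $j_*$ on $\pi_n\Hs$ is the image of the connecting map $\partial\colon\pi_nG\to\pi_n\Hs$. So it remains to see that $t\partial=0$ in degree $n$. The $p$-component of $\pi_nG=\pi_n^s$ is generated by the composite $\beta_2\circ\alpha_1$. Since $\partial$ is induced by a map of spaces, $t\partial(\beta_2\circ\alpha_1)=t\partial(\beta_2)\,\alpha_1$, which vanishes by (iii).
\end{proof}

\subsection{A framed manifold fibred over a sphere}

\begin{proposition}\label{prop:P}
There are a closed manifold $P$ of dimension $2b$, a smooth fibre bundle $\pi\colon P\to S^{N-1}$, and an embedding $\R^{d-1}\times P\subset\R^{n-1}$ whose stable Pontryagin--Thom class has $p$-component $\pm\beta_1^2$.
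\end{proposition}
\begin{proof}
We use the composition method of Burghelea--Lashof \cite{BL} and Crowley--Schick \cite{CS}. Let $\Theta_i=\pi_i(PL/O)$ be the group of homotopy $i$-spheres. Morlet's theorem gives
$$
\pi_i\Diff_\partial(D^{b-1})\cong\pi_{i+b}(PL_{b-1}/O_{b-1}).
$$
Under this isomorphism, stabilization to $\pi_{i+b}(PL/O)$ becomes the Gromoll map to $\pi_0\Diff_\partial(D^{i+b-1})=\Theta_{i+b}$, see \cite[\S2]{CS}. For $i=0$ it is bijective.

By \cite{KM}, some homotopy $b$-sphere represents $\beta_1$ in the cokernel of $J$. Let $\sigma\in\pi_b(PL_{b-1}/O_{b-1})$ be the corresponding class. The element $\beta_1$ desuspends to $S^{2p-1}$ \cite{Tod}, so it has a representative $\beta\in\pi_{2b}(S^b)$. The composite $\sigma\circ\beta$ is an element of $\pi_b\Diff_\partial(D^{b-1})$. Its Gromoll image $\Sigma\in\Theta_{2b}$ has the same image in $\pi_{2b}(G/O)$ as $\pm\beta_1^2$. Since the image of $J$ has no $p$-torsion in even degrees, every framing of $\Sigma$ has $p$-component $\pm\beta_1^2$.

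Use $\sigma\circ\beta$ as the clutching function of an $S^{b-1}$-bundle $P\to S^{b+1}=S^{N-1}$. Its total space is obtained from the product by regluing along the disc $D^b\times D^{b-1}$, so
$$
P\cong(S^{b+1}\times S^{b-1})\,\#\,\Sigma .
$$

We embed $\Sigma$ by a standard surgery argument, compare \cite{Lev}. Since $d-2\geqslant2p-1$, the classes $\pm\beta_1^2$ come from $\pi_{2b}$ of the space of self-equivalences of $S^{d-2}$. By coning, they define fibrewise self-equivalences of the pair $S^{2b}\times(D^{d-1},S^{d-2})$. The normal invariants of these are the images of $\pm\beta_1^2$ in $\pi_{2b}(G/O)$, see \cite{Sch}. One of them therefore has the same normal invariant as $\Sigma\times D^{d-1}\to S^{2b}\times D^{d-1}$. The manifold $S^{2b}\times D^{d-1}$ and its boundary are simply connected. By Wall's $\pi$--$\pi$ theorem \cite[Theorem 3.3]{Wall} and the $h$-cobordism theorem,
$$
\Sigma\times D^{d-1}\cong S^{2b}\times D^{d-1}\subset\R^{n-1}.
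$$
Finally, embed $S^{b+1}\times S^{b-1}$ far away as a hypersurface of an affine $\R^{2b+1}\subset\R^{n-1}$, with its bounding framing, and take the framed connected sum.
\end{proof}

\section{Generating functions of Lagrangian knots}\label{sec:gf}

We identify $\C^n$ with $T^*\R^n$, so that $R_0(x,y)=(x,-y)$, and equip $J^1\R^n=\C^n\times\R$ with the contact form $dz-y\,dx$. All contactomorphisms preserve the coorientation. A \emph{long Legendrian} is a properly embedded Legendrian in $J^1\R^n$ that agrees with the zero section outside a compact set. Isotopies of long Legendrians are compactly supported. Their isotopy classes form a commutative monoid under juxtaposition $\#$. Every Lagrangian knot has a unique lift to a long Legendrian.

\subsection{The tube class}
A smooth function $F\colon\R^n\times\R^{k+l}\to\R$ \emph{generates} $\Lambda$ if the set $\{\partial_wF=0\}$ is cut out transversely and is mapped diffeomorphically onto $\Lambda$ by $(x,w)\mapsto(x,\partial_xF,F)$. Write $F_x=F(x,\cdot)$. We call $F$ \emph{admissible} if
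\begin{itemize}
\item $F_x=Q_{k,l}$ for $x$ outside a compact set,
\item there is a continuous family $h_x\in\T_{k,l}$ such that $\nabla F_x-\nabla h_x$ is uniformly bounded,
\item $|\partial_xF|\leqslant C(1+|w|^2)$ for some constant $C$.
\end{itemize}
The family $h_x$ is determined by $F$ and defines a class $\tau(F)\in\pi_n\T$. This class is unchanged by adding squares of new variables.

The first lemma is Chekanov's lifting theorem \cite{Che}, with Chaperon's formula \cite{Cha}, adapted to this class of functions.

\begin{lemma}\label{lem:lift}
If $\Lambda$ has an admissible generating function $F$ and $\Lambda'$ is isotopic to $\Lambda$, then $\Lambda'$ has an admissible generating function $F'$ with $\tau(F')=\tau(F)$.
\end{lemma}
\begin{proof}
Extend the isotopy to a compactly supported contact isotopy and subdivide it. We may then assume that $\Lambda'=\phi(\Lambda)$, where $\phi(x,y,z)=(X,Y,Z)$ has support in a fixed compact set and is $C^2$-close to the identity. The closeness we need will not depend on $F$.

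Write $dZ-Y\,dX=\lambda(dz-y\,dx)$ and put $u=z+y\cdot(X-x)$. Then $(X,y,u)$ are global coordinates, and $Z=\Gamma(X,y,u)=u+S(X,y,u)$ with $S$ compactly supported and $C^2$-small. Differentiating gives
\begin{equation}\label{eq:Gamma}
\Gamma_u=\lambda,\qquad\Gamma_X=Y-\lambda y,\qquad\Gamma_y=-\lambda(X-x).
\end{equation}
Consider the function
\begin{equation}\label{eq:uncut}
\Gamma\big(X,\ y,\ F(X-\xi,w)+y\cdot\xi\big)
\end{equation}
with base variable $X$ and fibre variables $(w,\xi,y)$. With $x=X-\xi$, its critical point equations, divided by $\Gamma_u$, read
$$
\partial_wF(x,w)=0,\qquad y=\partial_xF(x,w),\qquad \xi+\Gamma_y/\Gamma_u=0 .
$$
In the variables $(x,w,\xi,y)$, the first two cut out $\Lambda\times\R^n_\xi$ transversely. Since $S$ is small, the third has exactly one solution $\xi$ for each point of $\Lambda$, and this solution is nondegenerate. By \eqref{eq:Gamma}, the function \eqref{eq:uncut} generates $\phi(\Lambda)$.

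To make it admissible we cut it off. Choose $r\geqslant1$ and $c_0>0$ with $|\partial_wF|\geqslant c_0|w|$ for $|w|\geqslant r$. Let $\kappa=\chi(w)\chi'(\xi)$, where $\chi$ and $\chi'$ have compact support and values in $[0,1]$, and
$$
\chi'=1\text{ for }|\xi|\leqslant2,\qquad \chi=1\text{ for }|w|\leqslant2r,\qquad |\nabla\chi|\leqslant\delta/|w|.
$$
Such a $\chi$ exists for every $\delta>0$. Set
$$
U=F(X-\kappa\xi,w)+y\cdot\xi,\qquad F'=U+\kappa\,S(X,y,U).
$$
We may assume $|S_u|,|S_y|\leqslant\frac12$. The equation $\partial_yF'=(1+\kappa S_u)\xi+\kappa S_y=0$ then forces $|\xi|\leqslant1$. In that region
$$
\partial_wF'=(1+\chi S_u)\big(\partial_wF-(\xi\cdot\partial_xF)\nabla\chi\big)+S\,\nabla\chi ,
$$
which is nonzero for $|w|\geqslant r$ if $\delta$ is small. So the fibre critical points of both $F'$ and \eqref{eq:uncut} lie in the open set where $\kappa=1$ identically, and $F'$ generates $\phi(\Lambda)$.

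The difference $F'-F(X,w)-y\cdot\xi$ has bounded first derivatives and vanishes for large $X$. After a fixed linear change of variables turning $y\cdot\xi$ into $Q_{n,n}$, the function $F'$ is therefore admissible, and its family of tubes is a stabilization of $h_x$.
\end{proof}

The second lemma is the analogue of \cite[\S\S3--4]{OAI}, see also \cite{Kra}. We give a direct proof.

\begin{lemma}\label{lem:zero}
If an admissible function $F$ generates the zero section, then $\tau(F)=0$.
\end{lemma}
\begin{proof}
Let $x$ range over $S^n=\R^n\cup\{\infty\}$. Each $F_x$ has exactly one critical point. It is nondegenerate, of index $k$ and of value $0$. Stabilize so that $k>n$ and $m:=k+l>2k+n+2$. Since $\pi_nBO=0$, the bundle of negative eigenspaces of the Hessians is trivial.

Replace $h_x$ by a close approximation that is smooth away from $w=0$, and interpolate between $F_x$ and $h_x$ on an annulus $r/2\leqslant|w|\leqslant r$ with $r$ large. This creates no critical points, so we may assume that $F_x=h_x$ for $|w|\geqslant r$. Choose $C$ larger than $|F_x|$ and $|h_x|$ on the ball $B=\{|w|\leqslant r\}$. Choose a compactly supported $\chi\colon\R^m\to[0,1]$ with $\chi=1$ near $B$ and $2C|\nabla\chi|<|\nabla h_x|$ outside $B$. For $c\in[-C,C]$ put
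$$
f_{x,c}=F_x-C+(C-c)\chi .
$$
This function equals $F_x-c$ on $B$ and has no critical points outside $B$.

To a function $f$ that equals $h_x$ plus a constant at infinity, we associate the homogeneous $C^1$ function on $\R^{m+1}$ given by
$$
\hat f(w,t)=\begin{cases}t^2f(w/t),&t>0,\\ h_x(w)-Ct^2,&t\leqslant0.\end{cases}
$$
It is regular if and only if $0$ is a regular value of $f$. Let $W_{x,c}\subset S^m$ be the negative domain of $\hat f_{x,c}$. We examine the two ends $c=\pm C$.

The linear homotopy from $f_{x,C}$ to $h_x-C$ is negative on $B$ and has no critical points outside $B$. So the family $\hat f_{x,C}$ is homotopic to $h_x(w)-Ct^2$, which represents $\tau(F)$.

The linear homotopy from $f_{x,-C}$ to $h_x+C$ is positive on $B$ and has no critical points outside $B$. So the family $\hat f_{x,-C}$ is homotopic to $h_x(w)+Ct|t|$. This function is nondecreasing in $t$, while $t\sqrt{|w|^2+t^2}$ has positive $t$-derivative away from the origin. The linear homotopy between the two is therefore regular. Hence the family $W_{x,-C}$ is isotopic to the constant family given by the lower hemisphere.

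As $c$ increases from $-C$ to $C$, the domains $W_{x,c}$ change by an isotopy, except that a $k$-handle is attached at $c=0$. By the parametric Morse lemma and isotopy extension, the family $W_{x,C}$ is isotopic to the union of the lower hemisphere with thin tubular neighbourhoods of a family of neatly embedded $k$-discs in the upper hemisphere. These discs form a trivial bundle over $S^n$. Since $m>2k+n+2$, general position shows that the family of discs is isotopic to a constant one. The same then holds for $W_{x,C}$. Thus $\tau(F)$ is freely null-homotopic, and hence zero.
\end{proof}

Call a long Legendrian $\Lambda$ \emph{invertible} if there is a $\Lambda'$ such that $\Lambda\#\Lambda'$ is isotopic to the zero section and both $\Lambda$ and $\Lambda'$ have admissible generating functions. We write $\overline\Lambda$ for the image of $\Lambda$ under $(x,y,z)\mapsto(x,-y,-z)$, and $\rho$ for the lift to $J^1\R^n$ of the reflection $x_1\mapsto-x_1$.

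\begin{corollary}\label{cor:tau}
For invertible $\Lambda$, the class $\tau(\Lambda):=\tau(F)$ is independent of the admissible generating function $F$ and depends only on the isotopy class of $\Lambda$. Invertibility is preserved by $\#$, by $\rho$ and by conjugation, and
$$
\tau(\Lambda_1\#\Lambda_2)=\tau(\Lambda_1)+\tau(\Lambda_2),\qquad\tau(\rho\Lambda)=-\tau(\Lambda),\qquad\tau(\overline\Lambda)=\iota_*\tau(\Lambda).
$$
\end{corollary}
\begin{proof}
After stabilization, admissible functions can be juxtaposed, and their classes add. Let $F'$ generate an inverse $\Lambda'$. Lemmas~\ref{lem:lift} and \ref{lem:zero} give $\tau(F)=-\tau(F')$ for every admissible $F$ generating a Legendrian isotopic to $\Lambda$. For the last two formulas, note that $\rho\Lambda$ is generated by $F$ composed with the reflection, and that $\overline\Lambda$ is generated by $-F$.
\end{proof}

For a Lagrangian knot $K$ whose lift $\Lambda$ is invertible we set $\tau(K)=\tau(\Lambda)$.

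\subsection{Construction of the knot}
\begin{proof}[Proof of Proposition \ref{prop:B}]
Let $Q=Q_{N/2,N/2}$. Represent the class $a$ of Proposition~\ref{prop:class} by a family $h_u$, $u\in\R^d$, that is smooth away from $w=0$ and equals $Q$ for $|u|\geqslant1$. Cutting off $h_u-Q$ in a small ball around $w=0$ gives a smooth family $\tilde h_u$. We choose the ball so small that $|\nabla h_u|<1$ and $|\nabla\tilde h_u|<1$ on it.

Proposition~\ref{prop:P} provides an open set
$$
O=\R\times(\R^{d-1}\times P)=\R^d\times P\subset\R^n
$$
with coordinates $(u,m)$, where $u_1=x_1$. For $m\in P$ put $v=\pi(m)\in S^{N-1}$, and define $w_v\in\R^N$ by $\nabla Q(w_v)=v$. Set
$$
F(u,m,w)=Q(w)+(\tilde h_u-Q)(w+w_v)
$$
over $O$, and $F=Q$ elsewhere. Since $\nabla h_u$ is Lipschitz, $F$ is admissible. Its class is $\tau(F)=a\circ\vartheta$, where $\vartheta\colon S^n\to S^d$ is the Pontryagin--Thom collapse of $O$. By Proposition~\ref{prop:class}, this class is nonzero, of $p$-power order, and fixed by $\iota_*$.

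\emph{Step 1: $F$ generates a long Legendrian $\Lambda$.} In the variable $W=w+w_v$ we have
$$
F=\tilde h_u(W)-\langle v,W\rangle+\varphi(m),\qquad\varphi(m)=Q(w_v).
$$
So the fibre critical set over $O$ is
$$
\mathcal C=\{(u,m,W)\mid\nabla h_u(W)=\pi(m)\}.
$$
It is cut out transversely, even for fixed $u$. Indeed, variations of $m$ give all of $v^\perp$, because $\pi$ is a submersion, and the radial variation of $W$ gives $v$. On $\mathcal C$, Euler's identity gives
\begin{equation}\label{eq:jet}
F=-\tfrac12\langle v,W\rangle+\varphi,\qquad\partial_mF=-\langle d\pi,W\rangle+d\varphi .
\end{equation}
These quantities determine the components of $W$ parallel and orthogonal to $v$. Hence $F$ generates an embedded Legendrian, again even for fixed $u$. As $W$ is bounded on $\mathcal C$, it is a long Legendrian.

\emph{Step 2: $\Lambda$ is invertible.} Step 1 was carried out for fixed $u$. It therefore applies also to $F(\psi(x_1),x_2,\dots,x_n,w)$, for every smooth $\psi\colon\R\to\R$ equal to $-2$ outside a compact set. If $\psi$ rises to $2$ and then falls back, we obtain $\Lambda\#\rho\Lambda$ up to isotopy. The linear homotopy from $\psi$ to the constant $-2$ is an isotopy from this Legendrian to the zero section.

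\emph{Step 3: $\Lambda$ is diffeomorphic to $\R^n$ relative to infinity.} Each ray in $\R^N$ contains exactly one $W$ with $|\nabla h_u(W)|=1$. So $\mathcal C$ is the pullback of the bundle $\pi$ under the map
$$
\R^d\times S^{N-1}\to S^{N-1},\qquad(u,W)\mapsto\nabla h_u(W)/|\nabla h_u(W)| .
$$
This family of self-maps of $S^{N-1}$ is the image of $a$ under a homomorphism
$$
\pi_d\T_{N/2,N/2}\to\pi_d\,\mathrm{Map}(S^{N-1},S^{N-1})\cong\pi_d^s .
$$
The group $\pi_d^s$ has no $p$-torsion, so the family is homotopic, relative to large $|u|$, to the constant one given by $Q$. For the constant family the pullback is $O$. Hence there is a diffeomorphism $\mathcal C\to O$ that agrees with the projection for large $|u|$.

\emph{Step 4: the Lagrangian projection.} Let $g\colon\R^n\to(0,\infty)$ equal $e^{\mu x_1}$ near the compact set $\{|u|\leqslant1\}\subset O$ and equal $1$ outside a compact set. The admissible functions $g^sF$, $s\in[0,1]$, generate an isotopy from $\Lambda$ to a long Legendrian $\Lambda_1$. We claim that $\Lambda_1$ projects injectively to $\C^n$ when $\mu$ is large.

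A double point can only lie over a point $(u,m)$ with $|u|\leqslant1$. Let $W,W'$ be the two critical points and $z,z'$ the values of $F$ at them. Equality of the $m$-momenta and \eqref{eq:jet} give $W-W'=-2(z-z')v$. Equality of the $u_1$-momenta gives
$$
\mu|z-z'|=|\partial_{u_1}\tilde h_u(W)-\partial_{u_1}\tilde h_u(W')|\leqslant C|W-W'|=2C|z-z'|,
$$
where $C$ is a Lipschitz constant independent of $\mu$. For $\mu>2C$ we get $z=z'$, and so $W=W'$.

The projection $K$ of $\Lambda_1$ is thus a Lagrangian knot with $\tau(K)=a\circ\vartheta$. By Corollary~\ref{cor:tau}, $\tau(\overline K)=\iota_*\tau(K)=\tau(K)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Making a knot real}
The pair $(\C^n,K)$ arises from $(\C^n,\R^n)$ by replacing a compact set disjoint from $\R^n$ with another one. We shall move this set off its own conjugate, and then perform the replacement twice, symmetrically.

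\begin{proof}[Proof of Proposition \ref{prop:A}]
Apply the Weinstein neighbourhood theorem to $K$, relative to the region where $K$ is standard. We obtain compact sets $A\subset\C^n\setminus\R^n$ and $A'\subset\C^n\setminus K$ and a symplectomorphism
\begin{equation}\label{eq:e}
e\colon\C^n\setminus A\to\C^n\setminus A',\qquad e(\R^n)=K,
\end{equation}
that is the identity outside a compact set. After rescaling, this compact set contains $A\cup A'$ and lies in the open unit ball $B$.

Let $T_\pm$ be the translations by $\pm2$ in the $x_1$-direction, and put $B_\pm=T_\pm B$. The antisymplectic map $\sigma=R_0T_-T_+^{-1}$ takes $B_+$ to $B_-$. Put
$$
A_+=T_+A,\qquad A_-=\sigma A_+,\qquad A'_+=T_+A',\qquad A'_-=\sigma A_+' .
$$
Define a symplectomorphism
$$
E\colon\C^n\setminus(A_+\cup A_-)\to\C^n\setminus(A'_+\cup A'_-)
$$
as $e_+=T_+eT_+^{-1}$ on $B_+$, as $\sigma e_+\sigma^{-1}$ on $B_-$, and as the identity elsewhere. Then $E(\R^n)=K\#\overline K$.

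\emph{Claim.} There is a Hamiltonian diffeomorphism $\Psi$, compactly supported in $\C^n\setminus\R^n$, such that $R'=\Psi^{-1}R_0\Psi$ agrees with $\sigma$ near $A_+$.

On $\C^n\setminus\R^n$ write $\hat y=y/|y|$, $s=x\cdot\hat y$ and $x^\perp=x-s\hat y$. For $t,r\geqslant0$ consider the maps
$$
\gamma_t(x,y)=(x+t\hat y,\ y),\qquad
\nu_r(x,y)=\Big(s\hat y+\frac{|y|}{|y|+r}\,x^\perp,\ y+r\hat y\Big).
$$
Up to sign, these are the Hamiltonian flows of $|y|$ and of $s$. The map $\gamma_t$ preserves $|y|$ and adds $t$ to $s$. The map $\nu_r$ preserves $s$, adds $r$ to $|y|$, and does not increase $|x|$. Finally, $R_0$ preserves $x$ and $|y|$ and changes the sign of $s$.

We move a pair $(g,g')$ of embeddings of a neighbourhood of $A$ into $\C^n\setminus\R^n$, keeping $g(A)$ disjoint from $R_0g'(A)$. We start with $(T_+,T_-)$, for which these two sets are $A_+$ and $A_-$.
\begin{enumerate}
\item[(i)] Follow $(T_+\nu_r,T_-)$ for $r\in[0,1]$. The two sets are separated by the sign of $x_1$. At the end, the first lies in $\{|y|>1\}$ and the second in $\{|y|<1\}$.
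\item[(ii)] Undo the two translations, and then apply $\gamma_t$, $t\in[0,1]$, to both embeddings. This leads to $(\gamma_1\nu_1,\gamma_1)$. The two sets remain separated by $|y|$.
\item[(iii)] Follow $(\gamma_1\nu_r,\gamma_1)$ as $r$ decreases from $1$ to $0$. Since $|s|<1$ on $A$, the first set stays in $\{s>0\}$ and the second in $\{s<0\}$.
\end{enumerate}
Near each of the two moving sets the motion is generated by a Hamiltonian function. Cutting off these functions gives $\Psi$ with
$$
\Psi T_+=\gamma_1,\qquad\Psi R_0T_-=R_0\gamma_1\qquad\text{near }A.
$$
Hence $R'T_+=R_0T_-$ near $A$, which proves the claim.

The antisymplectic involution $R'$ has fixed point set $\R^n$ and exchanges $A_+$ with $A_-$. Therefore
$$
R=ER'E^{-1}
$$
is an antisymplectic involution of $\C^n\setminus(A_+'\cup A_-')$. Let $V\subset B_+$ be an open neighbourhood of $A_+$ on which $R'=\sigma$. The set $e_+(\C^n\setminus V)$ is closed, so its complement $V'$ is an open neighbourhood of $A'_+$. Since $E\sigma=\sigma E$ on $B_+\setminus A_+$, we have $R=\sigma$ on $V'\setminus A_+'$, and hence $R=\sigma^{-1}$ on $\sigma(V')\setminus A'_-$.

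Thus $R$ extends smoothly to $\C^n$, by $\sigma$ on $A_+'$ and by $\sigma^{-1}$ on $A'_-$. The extension is an antisymplectic involution that equals $R_0$ outside a compact set, and $\Fix(R)=E(\R^n)=K\#\overline K$.
\end{proof}

Call a knot \emph{smoothly standard} if the map $e$ in \eqref{eq:e} can be chosen to be the restriction of the time-one map of a compactly supported smooth isotopy of $\C^n$. Sums of smoothly standard knots are smoothly standard.

\begin{lemma}\label{lem:smooth}
Let $n=4p^2-7$.
\begin{enumerate}
\item[(1)] For every Lagrangian knot $K$, the sum of $2^i$ copies of $K$ is smoothly standard for some $i$.
\item[(2)] If $K$ is smoothly standard, the involution in Proposition~\ref{prop:A} can be chosen of the form $fR_0f^{-1}$, where $f$ is the time-one map of a compactly supported smooth isotopy.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Haefliger \cite{Hae}, the parametrization $\R^n\to K\subset\R^{2n}$ is isotopic to the inclusion with compact support, since $n\geqslant4$. Extend this to an ambient isotopy. By uniqueness of tubular neighbourhoods, the only obstruction to making its time-one map agree with $e$ near $\R^n$ is the difference of the normal framings. This is an element of $\pi_nSO(n)$, and it is additive under $\#$. For $n\equiv5\bmod8$ the group $\pi_nSO(n)$ is a finite $2$-group \cite{Ker}. Once the obstruction vanishes, it remains only to enlarge $A$.

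(2) The extension of $e$ maps $A$ onto $A'$. The formula defining $E$ now gives a diffeomorphism of all of $\C^n$, isotopic to the identity with compact support, and $R=ER'E^{-1}$ holds everywhere. Take $f=E\Psi^{-1}$.
\end{proof}

\subsection{Legendrians in the sphere}
Let $S^n\subset S^{2n+1}$ be the real sphere and fix a point $\infty\in S^n$. The Cayley transform gives an $O(n)$-equivariant contactomorphism of pairs
$$
(S^{2n+1}\setminus\{\infty\},\ S^n\setminus\{\infty\})\cong(J^1\R^n,\R^n).
$$
So a long Legendrian $\Lambda$ has a closure $\widehat\Lambda\subset S^{2n+1}$, and $\rho$ extends to the sphere.

\begin{lemma}\label{lem:germ}
Let $\phi$ be a germ of a contactomorphism of $(J^1\R^n,0)$ that preserves the zero section and its orientation. Then $\phi$ is the germ of the time-one map of a contact isotopy that preserves the zero section and is supported in any given neighbourhood of $0$.
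\end{lemma}
\begin{proof}
Let $\delta_s(x,y,z)=(sx,sy,s^2z)$. The germs $\delta_s^{-1}\phi\delta_s$ extend smoothly to $s=0$. The limit is the lift of a linear conformally symplectic map of $\C^n$ that has positive conformal factor and preserves the oriented subspace $\R^n$. Such maps form a connected group. So $\phi$ is joined to the identity by a smooth path of germs preserving $0$ and the zero section. The contact Hamiltonians of this path vanish on the zero section, and we cut them off.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $\Lambda$ and $\Lambda'$ be connected invertible long Legendrians. If a contactomorphism $\phi$ of $S^{2n+1}$ maps $\widehat\Lambda$ to $\widehat\Lambda'$, then $\tau(\Lambda')=\pm\tau(\Lambda)$.
\end{lemma}
\begin{proof}
Vector fields on $\widehat\Lambda'$ extend to contact vector fields, so we may assume that $\phi(\infty)=\infty$. Replacing $\Lambda$ by $\rho\Lambda$ if necessary, which changes the sign of $\tau$, we may assume that $\phi$ preserves the orientation of $S^n$ near $\infty$. By Lemma~\ref{lem:germ}, applied in a chart at $\infty$, we may then assume that $\phi$ is the identity near $\infty$.

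Now $\phi$ is a compactly supported contactomorphism of $J^1\R^n$. Let $\phi_s$ be its conjugate by the translation $z\mapsto z+s$. For large $s$ the support of $\phi_s$ misses $\Lambda$. Hence $\phi_s(\Lambda)$ is an isotopy from $\Lambda'$ to $\Lambda$, and Corollary~\ref{cor:tau} applies.
\end{proof}

\subsection{Real Lagrangians in $\C P^n$}
\begin{proof}[Proof of Main Theorem]
Take the knot of Proposition~\ref{prop:B}, and let $K$ be a smoothly standard sum of $2^i$ copies of it. Since $p$ is odd, $\tau_0=\tau(K)=\tau(\overline K)$ is still nonzero and of $p$-power order. For $1\leqslant j\leqslant(p-1)/2$ let $K_j$ be the sum of $j$ copies of $K$. Let $\Lambda_j$ be the Legendrian lift of $K_j\#\overline K_j$, and let $\Lambda_0$ be the zero section. Then $\tau(\Lambda_j)=2j\tau_0$.

By Proposition~\ref{prop:A} and Lemma~\ref{lem:smooth}, $K_j\#\overline K_j$ is the fixed point set of an antisymplectic involution $f_jR_0f_j^{-1}$ of $\C^n$. After conjugating by a dilation, the isotopy from the identity to $f_j$ is supported in an arbitrarily small ball around $0$. The Darboux chart $\zeta\mapsto[\zeta:\sqrt{1-|\zeta|^2}\,]$ of $\C P^n$ commutes with complex conjugation. We transplant $f_j$ through this chart and obtain antisymplectic involutions $R_j=f_jR_0f_j^{-1}$ of $\C P^n$. They satisfy (2).

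To prove (1), put $L_j=\Fix(R_j)$. The preimage of $L_j$ under the Hopf map is foliated by Legendrian leaves, which the circle action permutes transitively. One leaf $\widetilde L_j$ is obtained from $S^n$ by inserting two small copies of $\Lambda_j$, through contact charts $\psi$ and $-\psi$ at antipodal points. Since $n$ is odd, the antipodal map preserves the orientation of $S^n$, so the two charts induce the same orientation. We choose $\infty$ outside both charts, and the Cayley transform compatible with this orientation. Shrinking the inserted copies is a Legendrian isotopy. By Lemma~\ref{lem:germ}, $\widetilde L_j$ is therefore Legendrian isotopic to the closure of $\Lambda_j\#\Lambda_j$, and
$$
\tau(\Lambda_j\#\Lambda_j)=4j\tau_0 .
$$

Suppose that a symplectomorphism of $\C P^n$ maps $L_i$ to $L_j$. As $\C P^n$ is simply connected, it lifts to an automorphism of the Hopf bundle that preserves the contact form. After a rotation, the lift maps $\widetilde L_i$ to $\widetilde L_j$. Legendrian isotopy extension and Lemma~\ref{lem:closure} give $4(i\pm j)\tau_0=0$ for one of the two signs. So $p$ divides $i-j$ or $i+j$. Since $0\leqslant i,j\leqslant(p-1)/2$, we conclude that $i=j$.
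\end{proof}

\section{Real symplectic structures on $\C P^n$}\label{sec:kahler}

A symplectic form $\omega$ on $\C P^n$ is \emph{real} if $R_0^*\omega=-\omega$. Two real forms are \emph{deformation equivalent} if they are joined by a path of real symplectic forms, after one of them is pulled back by a diffeomorphism commuting with $R_0$.

\begin{corollary}\label{cor:kahler}
Let $p\geqslant7$ be a prime and $n=4p^2-7$. There are $(p+1)/2$ real symplectic forms on $\C P^n$ that are all isotopic to $\FS$ as symplectic forms, but are pairwise not deformation equivalent as real forms. Only one of them is deformation equivalent to a form that is K\"ahler for a complex structure making $R_0$ antiholomorphic.
\end{corollary}
\begin{proof}
Take $\omega_j=f_j^*\FS$, with $f_0=\mathrm{id}$. These forms are real and isotopic to $\FS$. Since $b_2(\C P^n)=1$, a path of real symplectic forms can be rescaled to have constant cohomology class, and Moser's argument can be run equivariantly. So if $\omega_i$ and $\omega_j$ are deformation equivalent, a diffeomorphism commuting with $R_0$ takes one to a positive multiple of the other. The multiple is $1$, because the volumes agree. Then $R_i$ and $R_j$ are conjugate by a symplectomorphism, and $i=j$ by the main theorem.

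For the last statement, recall that a K\"ahler manifold diffeomorphic to $\C P^n$ with $n$ odd is biholomorphic to $\C P^n$ \cite{HK}. An antiholomorphic involution of $\C P^n$ with fixed points is projectively conjugate to $R_0$, and the real K\"ahler forms of the standard complex structure form a convex set. Hence every form as in the statement is deformation equivalent to $\omega_0$.
\end{proof}

\begin{remark}
The method reaches only the dimensions $n=4p^2-7$. It does not decide uniqueness in $\C P^3$ or in any even complex dimension. All our examples are diffeomorphic to $\R P^n$, and we do not know whether this holds for every real Lagrangian in $\C P^n$.
\end{remark}

\end{document}
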